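\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title{Whole-plane $\SLE_{\kappa'}(\rho)$ in the boundary-filling regime:\\ flow line loops and time-reversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
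We determine, for every $\kappa'>4$, which whole-plane $\SLE_{\kappa'}^\mu(\rho)$ processes have time-reversal symmetry. They are those with $\rho\ge\kappa'/2-4$ when $\kappa'\in(4,8]$ and those with $\rho=0$ when $\kappa'>8$; the spiraling rate $\mu$ plays no role. This settles a problem left open by Ang and Yu.

When $\kappa'\ge8$ and $-2<\rho\le\kappa'/2-4$ we also identify the time-reversal: it is a whole-plane $\SLE_{\kappa'}^{-\mu}(-4-\rho)$ process. In the same range we show that the curve is determined by the Gaussian free field with which it is coupled, as Miller and Sheffield expected.
\end{abstract}

\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Overview}

Whole-plane $\SLE_\kappa^\mu(\rho)$ is a random curve from $0$ to $\infty$ with a force point of weight $\rho>-2$ and a drift $\mu\in\R$ which makes it spiral. By its {\bf time-reversal} we mean its image under $z\mapsto1/z$, run backwards. The curve is {\bf reversible} if its time-reversal has the same law as the curve itself, up to reparameterization. We write $\kappa'$ in place of $\kappa$ for values larger than $4$, and we set
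\[ \rho_c=\frac{\kappa'}{2}-4. \]
This is the weight at or below which the curve fills its own outer boundary.

Zhan \cite{Zhan} proved reversibility for $\kappa\le4$ and $\rho=0$. Miller and Sheffield \cite[Theorem~1.20]{IG4} proved it for $\kappa<4$ and all $\rho>-2$, and for $\kappa'\in(4,8]$ and $\rho\ge\rho_c$. For $\kappa'>8$ and $\rho\geq\rho_c$ they described the time-reversal and found that it has a different law \cite[Remark~1.21]{IG4}. They did not treat $\rho<\rho_c$, where the boundary of the lifted curve is not a local set of the Gaussian free field (GFF) \cite[Remark~1.22]{IG4}.

Ordinary whole-plane $\SLE_{\kappa'}$ with $\kappa'>8$ belongs to this last regime. Its reversibility was conjectured by Viklund and Wang \cite{VW} and proved by Ang and Yu \cite{AY}, by means of a radial mating-of-trees theorem in Liouville quantum gravity. Ang and Yu record the case $\kappa'>8$, $\rho\in(-2,\rho_c]\setminus\{0\}$ as an open problem.

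This article treats the regime $\rho\le\rho_c$. Its contributions are the following.
\begin{enumerate}
\item A complete list of the reversible processes with $\kappa'>4$.
\item An explicit description of the time-reversal for $\kappa'\ge8$ and $\rho\le\rho_c$. This gives a proof of the Ang--Yu theorem which does not use quantum gravity, and extends that theorem to $\mu\neq0$.
\item A proof that, for these parameters, the curve is a function of the GFF.
\end{enumerate}

The following picture motivates the argument. In imaginary geometry, the curve lives on a random cone of opening angle $\varphi\le\pi$, and the boundary of its past is a straight line which goes around the apex and crosses itself. On a flat cone, directions are defined only modulo $\varphi$. Among the corresponding lines through a given point, however, exactly one has that point on the loop which it forms. We prove the analogous statement for GFF flow lines. It implies that the boundary of the past can be recognized from the field near it. This yields a Markov property in both directions of time.

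\subsection{Statements of main results}

\subsubsection{Time-reversal symmetry}

\begin{theorem}\label{thm::classification}
Fix $\kappa'>4$, $\rho>-2$ and $\mu\in\R$. Whole-plane $\SLE_{\kappa'}^\mu(\rho)$ is reversible if and only if either
\begin{enumerate}[(i)]
\item $\kappa'\in(4,8]$ and $\rho\ge\tfrac{\kappa'}{2}-4$, or
\item $\kappa'>8$ and $\rho=0$.
\end{enumerate}
\end{theorem}

The new assertions are non-reversibility for all the remaining weights $\rho<\rho_c$, and reversibility in case (ii) when $\mu\ne0$.

\subsubsection{The law of the time-reversal}

$\SLE_{\kappa'}(\rho)$ can also be defined for $\rho\in(-2-\kappa'/2,-2)$ by using principal values \cite{She,MSW}. We recall the definition in Section~\ref{subsec::sle}.

\begin{theorem}\label{thm::reversal}
Fix $\kappa'\ge8$, $\rho\in(-2,\tfrac{\kappa'}{2}-4]$ and $\mu\in\R$. The time-reversal of a whole-plane $\SLE_{\kappa'}^\mu(\rho)$ is a whole-plane $\SLE_{\kappa'}^{-\mu}(-4-\rho)$.
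\end{theorem}

Together with \cite[Remark~1.21]{IG4}, this describes the time-reversal for all $\kappa'\ge8$ and $\rho>-2$. The value $\rho=0$ is special because the driving function of $\SLE_{\kappa'}(-4)$ is a Brownian motion in its own filtration (Lemma~\ref{lem::minus_four}).

\subsubsection{The curve is determined by the field}

Let $\chi=\sqrt{\kappa'}/2-2/\sqrt{\kappa'}$. For $\alpha<-\chi$, \cite[Theorem~1.6]{IG4} couples a counterflow line started at $0$ with the field $h_{\alpha\beta}=h-\alpha\arg(\cdot)-\beta\log|\cdot|$, where $h$ is a whole-plane GFF. It is shown there that the field determines the curve when $\alpha\le-3\chi/2$. The authors expected the same for the remaining values of $\alpha$, which correspond to $\rho<\rho_c$.

\begin{theorem}\label{thm::determined}
Fix $\kappa'\ge8$, $\alpha\in(-3\chi/2,-\chi)$ and $\beta\in\R$. The counterflow line of $h_{\alpha\beta}$ from $0$ to $\infty$ is almost surely determined by $h_{\alpha\beta}$ modulo $2\pi(\chi+\alpha)$.
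\end{theorem}

\begin{remark}
For $\kappa'\in(4,8)$ and $\rho<\rho_c$ we prove that the curve is not reversible. We do not identify its time-reversal, and we do not prove the analog of Theorem~\ref{thm::determined}. Our proofs of Theorems~\ref{thm::reversal} and~\ref{thm::determined} use that the boundary of the past is a simple loop, which requires $\kappa'\ge8$.
\end{remark}

\section{Preliminaries}

In this section we fix coordinates and state the results that we take from the literature. Section~\ref{subsec::sle} concerns $\SLE$, Section~\ref{subsec::gff} its coupling with the GFF, and Section~\ref{subsec::flow} flow lines. Throughout,
\[ k=\sqrt{\kappa'},\qquad \lambda'=\frac{\pi}{k},\qquad \theta_c=\frac{2\lambda'}{\chi}=\frac{4\pi}{\kappa'-4},\qquad \varphi=\frac{(\rho+2)\lambda'}{\chi}=\frac{2\pi(\rho+2)}{\kappa'-4}. \]
Thus $\theta_c\le\pi$ when $\kappa'\ge8$, and $\varphi\in(0,\pi]$ when $\rho\in(-2,\rho_c]$.

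\subsection{$\SLE_{\kappa'}^\mu(\rho)$ processes}\label{subsec::sle}

We use the coordinate $z=e^{-ix}$ and identify subsets of the cylinder $\C/2\pi\Z$ with $2\pi$-periodic subsets of $\C$. The points $0$ and $\infty$ become the bottom and top ends of the cylinder, and $z\mapsto1/z$ becomes $x\mapsto-x$.

An {\bf upper domain} is a periodic, simply connected domain $D$ which contains a half-plane $\{\im x>c\}$ and is contained in another such half-plane. There is a unique conformal map $f\colon\h\to D$ with $f(y+2\pi)=f(y)+2\pi$ and $f(y)=y+it+o(1)$ at $i\infty$ for some $t\in\R$. We call $t$ the capacity, and we always use the branch of $\arg f'$ which tends to $0$ at $i\infty$.

The whole-plane Loewner chain driven by $W\colon\R\to\R$ consists of upper domains $D_t$ of capacity $t$, whose maps $g_t=f_t^{-1}$ satisfy
\[ \partial_tg_t(x)=\cot\frac{g_t(x)-W_t}{2}. \]
We put $K_t=\C\setminus D_t$. The curve $\eta'(t)=f_t(W_t)$ is a lift to $\C$ of the curve on the cylinder.

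Fix $\rho>-2-\kappa'/2$ with $\rho\ne-2$. Let $\theta$ be the stationary diffusion on $[0,2\pi]$ which is instantaneously reflected at the endpoints and in the interior satisfies
\[ d\theta_t=k\,dB_t+\Big(k^2\mu+\frac{\rho+2}{2}\cot\frac{\theta_t}{2}\Big)dt. \]
Equivalently, $\theta$ is a stationary continuous $[0,2\pi]$-valued solution of
\begin{equation}\label{eqn::cos}
d\cos\theta_t=-k\sin\theta_t\,dB_t-\Big(\frac{\rho+2}{2}(1+\cos\theta_t)+\frac{k^2}{2}\cos\theta_t+k^2\mu\sin\theta_t\Big)dt.
\end{equation}
Uniqueness in law for \eqref{eqn::cos} is standard: remove $\mu$ by the Girsanov theorem and apply the Yamada--Watanabe theorem near each endpoint. Define $(W,O)$ by
\begin{equation}\label{eqn::pair}
W_t-O_t=\theta_t,\qquad d\big(W_t+\tfrac{\rho}{2}O_t\big)=k\,dB_t+k^2\mu\,dt,
\end{equation}
with $W_0$ independent of $\theta$ and uniform modulo $2\pi$. {\bf Whole-plane $\SLE_{\kappa'}^\mu(\rho)$} is the chain driven by $W$.

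For $\rho>-2$ we have $dO_t=-\cot(\theta_t/2)\,dt$, and this is the process of \cite[Section~2.1]{IG4}, up to the sign convention for $\mu$. It is generated by a continuous curve. For $\rho<-2$ the same formula for $O$ holds as a principal value.

We will use the following standard facts when $\rho\in(-2,\rho_c]$; see \cite[Sections~2.1 and~4]{IG4} and \cite[Theorem~1.4 and Section~7]{IG1}.

\begin{enumerate}[({S}1)]
\item Let $s$ be a stopping time. The {\bf step} from $s$ is the part of $\eta'$ between time $s$ and the time at which $g_s(\eta')$ leaves the unit half-disk centered at $W_s$. The law of its image under $g_s$ is equivalent to that of a similarly stopped chordal $\SLE_{\kappa'}(\rho)$, with force point at the nearer of $O_s$ and $O_s+2\pi$. By the continuity of $W$, the durations of steps are bounded below on compact time intervals.

\item Chordal $\SLE_{\kappa'}(\rho)$ visits every boundary point beyond its force point. The outer boundary of its hull consists of a left and a right simple curve, which trace neither each other nor $\R$. Accordingly, the force point $f_t(O_t)$ is constant while $\theta_t\in(0,2\pi)$, and is otherwise pushed continuously along the old boundary by $\eta'$ or by $\eta'-2\pi$. We have $f_t([O_t,O_t+2\pi])\subseteq\eta'((-\infty,t])$. Moreover, $K_t$ contains a lower half-plane \cite[Lemma~2.6]{IG4}, so by scale invariance the sets $K_t$ exhaust $\C$.

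\item Let $Z=\{t:\theta_t\in\{0,2\pi\}\}$. If $\theta_s=0$ (resp.\ $2\pi$), then for a short time after $s$ the set $Z$ consists of the times at which the tip is the leftmost (resp.\ rightmost) point of the hull grown since $s$. Near either endpoint, $\theta$ is comparable to a Bessel process of dimension $1+2(\rho+2)/\kappa'$. Hence $Z$ has Hausdorff dimension $\frac12-\frac{\rho+2}{\kappa'}$ in every open interval that it meets.
\end{enumerate}

\subsection{Gaussian free fields}\label{subsec::gff}

Let $h_0$ be a whole-plane GFF modulo $\varphi\chi=(\rho+2)\lambda'$, lifted to a periodic field on $\C$, and put
\begin{equation}\label{eqn::field}
h(x)=h_0(x)-\frac{\rho+2}{2k}\re x+k\mu\im x.
\end{equation}
Then $h(\cdot+2\pi)=h-\varphi\chi$. This is the field $h_{\alpha\beta}$ in our coordinates, with $\alpha+\chi=-(\rho+2)/(2k)$ and $\beta=-k\mu$.

For $y\in\h$, let $S(y)=\log\sin(y/2)=\log(i/2)-iy/2+\log(1-e^{iy})$. Given an upper domain $D$ with map $g=f^{-1}$ and reals $O\le W\le O+2\pi$, define
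\begin{equation}\label{eqn::mean}
\Fh^{\rho,\mu}[D,W,O]=\im\Big(\frac2kS(g-W)+\frac\rho kS(g-O)-\chi\log g'+k\mu g\Big)-\lambda'.
\end{equation}
After the coordinate change $\Fh\mapsto\Fh\circ f-\chi\arg f'$, this function has boundary values
\begin{equation}\label{eqn::standard}
\lambda'-j\varphi\chi\ \text{ on }(O,W)+2\pi j,\qquad -\lambda'-j\varphi\chi\ \text{ on }(W,O+2\pi)+2\pi j,\qquad j\in\Z.
\end{equation}

For $\rho>-2$ the coupling of \cite[Theorem~1.6, Proposition~3.1 and Remark~4.8]{IG4} takes the following form. At each stopping time $s$ the set $K_s$ is local, and the conditional law of $h$ in $D_s$ is that of a periodic zero-boundary GFF plus $\Fh^{\rho,\mu}[D_s,W_s,O_s]$. A choice of lift of the curve goes together with a choice of representative of $h$: translating $\eta'$ by $2\pi$ adds $\varphi\chi$ to $h$.

During each step, $\eta'$ is a boundary emanating counterflow line of the conditional field, and so is determined by that field \cite[Theorem~1.2 and Proposition~3.4]{IG1}. In particular, $\eta'|_{[s,\infty)}$ is a function of $(D_s,W_s,O_s)$ and $h|_{D_s}$.

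We also need two facts about local sets \cite[Lemmas~3.9 and~3.11]{SS}, \cite[Section~2.2.3]{IG4}. First, a random closed set $A$ is local if, for each deterministic open set $U$, the event $\{A\subseteq U\}$ and the set $A$ on this event are determined by $h|_U$. Second, the conditional means associated with two local sets have the same boundary data along any arc near which the two sets coincide.

\subsection{Flow lines}\label{subsec::flow}

From here through Section~\ref{sec::reversal} we assume that $\kappa'\ge8$ and $\rho\in(-2,\rho_c]$.

Fix a countable, dense, periodic set $Q\subseteq\C$. For $x\in Q$ let $L_x$ and $R_x$ be the flow lines of $h$ from $x$ with angles $\pi/2$ and $-\pi/2$. Translating a flow line by $2\pi$ increases its angle by $\varphi$. All of the flow lines that we consider are translates of the $L_x$ and $R_x$. There are countably many of them, so the following statements hold for all of them simultaneously.

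\begin{enumerate}[({F}1)]
\item \cite[Theorems~1.2, 1.7 and~1.8]{IG4}. Flow lines are locally simple and miss every fixed point other than their starting point. A flow line stopped on leaving an open set is determined, together with its boundary data, by the field in that set.

When one flow line hits another, their height difference divided by $\chi$ is called the {\bf gap}. It lies in $(-\pi,\theta_c)$, and modulo $2\pi$ it equals the angle of the line on the left minus the angle of the line on the right. The lines cross if the gap is negative and merge if it is zero. If it is positive, they bounce off each other without crossing or tracing each other.

\item \cite[Theorems~4.1 and~4.12]{IG4}. Chordal $\SLE_{\kappa'}(\rho)$ is space-filling and its hull equals its range. When it hits a fixed point $w$, the outer boundary of its hull is a simple arc. This arc is formed by the flow lines from $w$ with angles $\pm\pi/2$, run until they reach the leftmost and rightmost points of the hull, and they carry the boundary data prescribed by the coupling. The point $w$ is visited only once, since otherwise it would lie on a flow line from another point of a countable dense set.
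\end{enumerate}

Suppose that one side of an arc of a flow line is a boundary interval of an upper domain $D$. After the coordinate change $h\mapsto h\circ f-\chi\arg f'$, the boundary data of the flow line is constant on this interval. We write the constant as
\[ -\lambda'-a\chi\quad\text{if the line runs from left to right,}\qquad \lambda'-a\chi\quad\text{if it runs from right to left,} \]
and we call $a\in\R$ the {\bf tilt} of the arc. Modulo $2\pi$, the angle of the line is $a-\pi/2$ in the first case and $a+\pi/2$ in the second. Translation by $2\pi$ increases the tilt by $\varphi$.

Suppose now that two consecutive boundary arcs of $D$ are flow lines, with tilts $a$ (on the left) and $b$ (on the right), and that one hits the other at their common endpoint. Then
\begin{equation}\label{eqn::gap}
\text{gap}=\begin{cases}a-b&\text{if they run in the same direction,}\\ b-a-\pi&\text{if they run towards each other.}\end{cases}
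\end{equation}
The first formula is the definition of the height difference. The second follows by passing to the wedge on the other side of the hitting line, which changes its tilt by $\pi$.

The next lemma says that no multiples of $2\pi$ are lost when we change the domain.

\begin{lemma}\label{lem::winding}
Let $D_1\subseteq D_2$ be upper domains bounded by simple curves.
\begin{enumerate}[(i)]
\item An arc of a flow line which lies on both boundaries has the same tilt in $D_1$ and in $D_2$.
\item Compute the boundary value of an arc of a flow line on $\partial D_1$ from the domain below $\partial D_1$, normalizing the conformal map at $-i\infty$. It exceeds the value computed from $D_1$ by $2\lambda'$ if the line runs from left to right, and by $-2\lambda'$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=f_2^{-1}\circ f_1$, and let $u$ belong to an open real interval which $F$ maps into $\R$. For (i) we must show that $\arg F'(u)=0$; a priori it lies in $2\pi\Z$. The function
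\[ q(s,s')=\frac{F(u+is)-F(u+is')}{i(s-s')},\qquad s,s'\ge0, \]
extended by $F'$ on the diagonal, is continuous and non-vanishing. It tends to $1$ as $\max(s,s')\to\infty$. Since $F(u)$ is real and $F(u+is)\in\h$, we have $\re q(s,0)>0$ for all $s$. So the branch of $\arg q$ which vanishes at infinity stays in $(-\pi/2,\pi/2)$ along $s'=0$. In particular $\arg F'(u)=0$.

By (i) and its mirror image, neither value in (ii) changes if we reroute a distant part of $\partial D_1$ through $D_1$. Reroute it through a horizontal segment lying above the rest of the curve. By comparison with half-planes, the windings normalized from above and from below both vanish on this segment. Flow line boundary data is obtained on both sides by propagating the winding from such a segment, and the right side exceeds the left side by $2\lambda'$.
\end{proof}

\section{Flow line loops}\label{sec::loops}

In Section~\ref{subsec::admissible} we show that, whenever $\eta'$ visits a point of $Q$, the boundary of its past is a loop of a particular kind. In Section~\ref{subsec::unique} we show that the field has no other loops of this kind, and we deduce Theorem~\ref{thm::determined}.

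\subsection{Admissible loops}\label{subsec::admissible}

An {\bf admissible loop} at $x\in Q$ is a pair of initial segments $L\subseteq L_x$ and $R\subseteq R_x$, ending at points $o$ and $o+2\pi$ respectively, with the following properties.
\begin{enumerate}[(a)]
\item The translates of $L\cup R$ by $2\pi\Z$, placed end to end, form a simple curve $\Gamma$.
\item Both $L$ and $R$ have tilt $0$ in the domain $D$ above $\Gamma$.
\item The lines $R_x$ and $L_x+2\pi$ cross or merge at $o+2\pi$, and near this point $D$ is the wedge between their incoming arcs.
\end{enumerate}
We call $x$ the {\bf tip} and $o$ the {\bf corner} of the loop, and we put $K=\C\setminus D$.

The domain $D$ lies on the left of $R$ and on the right of $L$. Property (c) has two consequences that we will use. Near $o+2\pi$, the set of points which are weakly on the left of $R_x$ and weakly on the right of $L_x+2\pi$ is contained in the union of $\ol D$ and the two lines. Also, each of the two lines enters $\inte K$ immediately after passing the corner.

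Let $Q'$ be the set of points of $Q$ which lie on the lifted curve $\eta'$. For $w\in Q'$, let $t_w$ be the time at which $\eta'$ hits $w$.

\begin{lemma}\label{lem::structure}
The following hold almost surely.
\begin{enumerate}[(i)]
\item $K_t=\eta'((-\infty,t])+2\pi\Z$ for all $t$. Each class in $Q/2\pi\Z$ is visited at exactly one time, and these times are dense.
\item For $w\in Q'$ and $t=t_w$, the arcs $f_t([O_t,W_t])$ and $f_t([W_t,O_t+2\pi])$ form an admissible loop $\Gamma_w$ at $w$.
\item Suppose that $v,w\in Q'$ and that $t_w>t_v$ belongs to the step from $t_v$. Then each of $L_w$ and $R_w$ stays in $\eta'([t_v,t_w])$ until a time after which it spends a non-trivial interval of time in $K_{t_v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S1) and local absolute continuity of the field, (F2) applies to the steps from all rational times and from all of the times $t_v$. Together with (S2), this gives (i).

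For (ii), fix $w$ and choose $v_0\in Q'$ so early that $K_{t_{v_0}}$ is disjoint from $\partial D_{t_w}$. Choose $v_0,v_1,\ldots,v_n=w$ in $Q'$ so that each $t_{v_{i+1}}$ belongs to the step from $t_{v_i}$. We prove the following by induction on $i$. At time $t_{v_i}$ the boundary is a simple curve in the coordinates $g_{t_{v_0}}$. Its left arc $f([O,W])$ is an initial segment of $L_{v_i}$, possibly followed by an arc of $\partial D_{t_{v_0}}$. The same holds for its right arc $f([W,O+2\pi])$ and $R_{v_i}$. This is trivial for $i=0$.

By (F2), a step replaces an arc of the old boundary around the tip by a simple arc made of initial segments of $L_{v_{i+1}}$ and $R_{v_{i+1}}$. These segments have tilt $0$ by \eqref{eqn::standard}, and the boundary remains simple. Consider the point where the segment of $L_{v_{i+1}}$ ends. It is not the old force point, because the curve passes that point as soon as it hits it. There are two cases.
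\begin{itemize}
\item The segment ends on the old left arc. If it ends on $L_{v_i}$, then the gap is $0$ by \eqref{eqn::gap}, so the two lines merge. Whether or not this happens, the new left arc has the required form.
\item The segment ends on the translate by $-2\pi$ of the old right arc. Then its endpoint is the new force point, and the right arc is shortened accordingly. If the endpoint is on $R_{v_i}-2\pi$, then the gap is $\varphi-\pi\in(-\pi,0]$. The lines therefore cross or merge, and the new domain is the wedge between their incoming arcs.
\end{itemize}
The line $R_{v_{i+1}}$ is treated symmetrically. This completes the induction.

At time $t_w$ no part of $\partial D_{t_{v_0}}$ remains. Hence both arcs are segments of flow lines, and the corner was created as in the second case. This proves (ii). Finally, the two cases show that in the setting of (iii) each line merges with or crosses $\Gamma_v$ at the end of its segment. It then spends a positive time in $K_{t_v}$.
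\end{proof}

\subsection{Uniqueness of loops}\label{subsec::unique}

\begin{proposition}\label{prop::unique}
Almost surely, if $x\in Q$ has an admissible loop, then $x\in Q'$ and the loop is $\Gamma_x$.
\end{proposition}

\begin{proof}
Let $\Gamma^*$ be an admissible loop at $x$, and write $L^*,R^*,o^*,D^*,K^*$ for the associated objects. We study the first entry of the curve into $D^*$. Let
\[ t_0=\inf\{t:\eta'(t)\in D^*\}. \]
This time is finite, and $K_{t_0}\subseteq K^*$. Choose $j\in\Z$ so that $y=\eta'(t_0)+2\pi j$ lies in $(L^*\cup R^*)\setminus\{o^*\}$, and let $U$ be a small neighborhood of $y$.

Choose $v\in Q'$ with $t_v<t_0$, and a time $t_1>t_0$ in the step from $t_v$, such that $\eta'([t_v,t_1])+2\pi j\subseteq U$. By Lemma~\ref{lem::structure}(i) there are points $w\in Q'\cap D^*$ with $t_w\in(t_0,t_1)$ and $w\notin x+2\pi\Z$. For such a point, put
\[ L=L_w+2\pi j,\qquad R=R_w+2\pi j,\qquad \tau=j\varphi. \]
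Both $L$ and $R$ start in $D^*$. By Lemma~\ref{lem::structure}(iii), both spend a non-trivial interval of time in $K_{t_v}\subseteq K^*$ before leaving $U$. They do not hit $x$, and a line which only bounces stays on one side of the other line without tracing it. Using the first consequence of (c) when $y$ is the corner, we conclude:
\begin{equation}\label{eqn::exit}
\begin{gathered}
\text{each of $L$ and $R$ crosses or merges with one of the flow lines}\\
\text{which form $\Gamma^*\cap U$, coming from the side of $D^*$.}
\end{gathered}
\end{equation}

Call the angle of a flow line plus $\pi/2$ its \emph{direction}. The directions of $R,L,R^*,L^*$ and $L^*+2\pi$ are $\tau,\tau+\pi,0,\pi$ and $\pi+\varphi$. By (F1), a line of direction $\vartheta$ which comes from the side of $D^*$ can cross or merge with
\begin{equation}\label{eqn::ranges}
\begin{array}{ll}
R^*&\text{only if }\vartheta\in(-\pi,0],\\
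L^*&\text{only if }\vartheta\in[-\pi,0),\\
L^*+2\pi&\text{only if }\vartheta\in[\varphi-\pi,\varphi),
\end{array}\qquad\pmod{2\pi}.
\end{equation}
We now consider the three possible locations of $y$.

{\bf Case 1.} $y$ is neither the tip nor the corner. Then $\Gamma^*\cap U$ is a single flow line. A half-open interval of length $\pi$ cannot contain both $\tau$ and $\tau+\pi$ modulo $2\pi$. This contradicts \eqref{eqn::exit}.

{\bf Case 2.} $y=o^*+2\pi$. The lines which form $\Gamma^*\cap U$ are $R^*$ and $L^*+2\pi$. By \eqref{eqn::ranges}, both $\tau$ and $\tau+\pi$ lie in $(-\pi,\varphi)$ modulo $2\pi$. Since $\varphi\le\pi$, this gives
\begin{equation}\label{eqn::modpi}
\tau\in(0,\varphi)+\pi\Z.
\end{equation}
To remove the ambiguity modulo $\pi$, we use the tilts.

First we show that $w$ can be chosen so that it is joined to the top end by a path in $(D^*\cap D_{t_w})\cup\{w\}$. Take a path $\gamma$ in $D^*$ from the top end to a point $\eta'(t)\in D^*$ with $t\in(t_0,t_1)$. Let $t_2\in(t_0,t_1)$ be the first time at which the curve hits $\gamma$ on the cylinder. Choose $w$ with $t_w<t_2$ so close to $t_2$ that $\eta'([t_w,t_2])$ is contained in a ball in $D^*$. This arc joins $w$ to $\gamma$ within the closure of the Jordan domain $D_{t_w}$, so it can be pushed into $D_{t_w}\cup\{w\}$ without leaving the ball. Since $\gamma\subseteq D_{t_w}$, the claim follows.

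Let $c$ be the crosscut of $D^*$ formed by $L$ and $R$ up to their first visits to $\Gamma^*$. It is contained in $\Gamma_w\cap U$. Let $D_1$ be the top component of $D^*\setminus(c+2\pi\Z)$, and let $D_2$ be the top component of $D^*\cap D_{t_w}$. Both are bounded by simple curves (for $D_2$ this is Ker\'ekj\'art\'o's theorem on intersections of Jordan domains). By the choice of $w$, an arc of $c$ around $w+2\pi j$ lies on $\partial D_2$.

Apply Lemma~\ref{lem::winding}(i) to the inclusions $D_2\subseteq D_{t_w}$, $D_2\subseteq D_1$ and $D_1\subseteq D^*$. It shows that, on $\partial D_1$, the line $L$ runs to the left, the line $R$ runs to the right, and both have tilt $\tau$. It also shows that $R^*$ and $L^*+2\pi$ have tilts $0$ and $\varphi$.

At the right endpoint of $c$, the gap \eqref{eqn::gap} equals $\tau$ if $R$ hits $R^*$, and $\varphi-\tau-\pi$ if $R$ hits $L^*+2\pi$. Gaps lie in $(-\pi,\theta_c)\subseteq(-\pi,\pi)$, so in either case $\tau<\pi$. At the left endpoint, the gap equals $\tau-\pi$ if $L$ hits $R^*$, and $\varphi-\tau$ if $L$ hits $L^*+2\pi$. In either case $\tau>\varphi-\pi$. (If an endpoint of $c$ is the corner itself, use the arc of $\Gamma^*$ which borders $D_1$ there.)

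Together with \eqref{eqn::modpi}, these bounds give $0<\tau<\varphi$. This is impossible, as $\tau\in\varphi\Z$.

{\bf Case 3.} $y=x$. Then $z=x-2\pi j$ belongs to $Q'$ and $t_z=t_0$. By \eqref{eqn::ranges}, both $\tau$ and $\tau+\pi$ lie in $[-\pi,0]$ modulo $2\pi$, so $\tau\in\pi\Z$. Hence $L_z+2\pi j$ and $R_z+2\pi j$ are the lines $L_x$ and $R_x$ in some order. Thus $\Gamma_z$ and $\Gamma^*$ consist of initial segments of the same two lines.

Neither segment can be strictly shorter in $\Gamma_z$ than in $\Gamma^*$. Otherwise the line would enter $\inte K_{t_z}\subseteq\inte K^*$ right after the corner of $\Gamma_z$, while still running along $\Gamma^*$. Therefore $\Gamma^*\subseteq\Gamma_z$, and the two simple curves are equal. The arcs issuing from $x$ have tilt $0$ in $\Gamma^*$ and tilt $j\varphi$ in $\Gamma_z$. So $j=0$ and $x=z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::determined}]
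The hypothesis on $\alpha$ is equivalent to $\rho\in(-2,\rho_c)$. The admissible loops are determined by $h$, and changing the representative of $h$ only translates their tips by an element of $2\pi\Z$. By Lemma~\ref{lem::structure} and Proposition~\ref{prop::unique}, the field therefore determines the nested sets $K_{t_w}$, $w\in Q'$. These determine the curve on the cylinder, since the times $t_w$ are dense.
\end{proof}

\section{The time-reversal}\label{sec::reversal}

In this section we prove Theorem~\ref{thm::reversal}. We compute the conditional law of the field below a loop in Section~\ref{subsec::below}, and check that the reversed curve has a continuous driving function in Section~\ref{subsec::chain}. We identify this function in Section~\ref{subsec::identify}. The last argument is a version of the martingale characterization of $\SLE$ from \cite{SS} and \cite[Theorem~2.4]{IG1}, arranged so that it applies to weights below $-2$.

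Put
\[ \wh\rho=-4-\rho\in[-\kappa'/2,-2),\qquad\wh\mu=-\mu,\qquad\wh h(x)=h(-x). \]
The field $\wh h$ is of the form \eqref{eqn::field} with parameters $(\wh\rho,\wh\mu)$.

\subsection{The field below a loop}\label{subsec::below}

Fix a class in $Q/2\pi\Z$. Let $w\in Q'$ be its visited representative and let $o_w$ be the corner of $\Gamma_w$. The set $\wh D=-\inte K_{t_w}$ is an upper domain. Let $\wh g$ be its map onto $\h$, and put
\begin{equation}\label{eqn::hat_pair}
\wh W=\wh g(-w),\qquad\wh O=\wh g(-o_w-2\pi).
\end{equation}

\begin{proposition}\label{prop::below}
Given $(\Gamma_w,w,o_w)$ and $\eta'|_{[t_w,\infty)}$, the conditional law of $\wh h$ in $\wh D$ is that of a periodic zero-boundary GFF plus $\Fh^{\wh\rho,\wh\mu}[\wh D,\wh W,\wh O]$.
\end{proposition}

\begin{proof}
Let $U$ be a deterministic open subset of the cylinder. By Proposition~\ref{prop::unique}, we have $\Gamma_w\subseteq U$ if and only if some point in the class of $w$ has an admissible loop contained in $U$, and in that case this loop is $\Gamma_w$. By (F1), this event is determined by $h|_U$, as are the loop and its marked points on this event. Hence $\Gamma_w$ is a local set.

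Given $\Gamma_w$ and the field near it, the fields on its two sides are thus independent zero-boundary GFFs plus harmonic functions. The curve $\eta'|_{[t_w,\infty)}$ is a function of the marked loop and the field above it. Conditioning on this curve therefore has no effect on the field below.

It remains to identify the harmonic part $\Fh$ of $\wh h$ in $\wh D$. Away from the tip and the corner, its boundary data is that of the flow lines. By Lemma~\ref{lem::winding}(ii), the boundary values computed from below are $\lambda'$ on $R_w$ and $-\lambda'$ on $L_w$. The map $x\mapsto-x$ takes these arcs to the intervals $(\wh O,\wh W)$ and $(\wh W,\wh O+2\pi)$ respectively. Moreover, $\wh h(\cdot+2\pi)=\wh h-(\wh\rho+2)\lambda'$. So $\Fh$ has the boundary values \eqref{eqn::standard} with $\wh\rho$ in place of $\rho$. Consequently
\[ m=\big(\Fh-\Fh^{\wh\rho,\wh\mu}[\wh D,\wh W,\wh O]\big)\circ\wh g^{-1} \]
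is periodic and harmonic in $\h$, and it vanishes on $\R$ except possibly at the translates of $\wh W$ and $\wh O$. It is bounded near $i\infty$, since both terms differ from the linear part of $\wh h$ by a bounded function there.

We now rule out singularities at the exceptional points. Let $\wh h_\epsilon(x)$ denote the circle average. The supremum of $|\wh h_\epsilon(x)-\wh h_1(0)|/\log(1/\epsilon)$, over $\epsilon<1/2$ and $x$ in a bounded set, is finite \cite{HMP}. It is then integrable by Fernique's theorem. Differences of values of $\Fh$ are conditional expectations of differences of circle averages. Hence $\Fh(x)=O(\log(1/\operatorname{dist}(x,\partial\wh D)))$ near the boundary, and the Koebe distortion estimates give $m(y)=O(\log(1/\im y))$ near $\R$.

Extend $m$ by odd reflection. By the mean value property, it is $O(\log(1/|y-y_0|))$ near each exceptional point $y_0$. Its singularity there is thus a multiple of $\log|y-y_0|$, and the multiple is zero because $m$ is odd. So $m$ is bounded with zero boundary values, and $m=0$.
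\end{proof}

\subsection{The reversed Loewner chain}\label{subsec::chain}

\begin{lemma}\label{lem::chain}
The curve $t\mapsto-\eta'(-t)$, reparameterized by capacity $u$, generates a Loewner chain $(\wh D_u)$ with a continuous driving function $\wh W$. There is a continuous process $\wh O$ with $\wh O_u\le\wh W_u\le\wh O_u+2\pi$ such that \eqref{eqn::hat_pair} holds at the time $u_w$ at which the curve hits $-w$, for every $w\in Q'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem::structure}, the complement of $\eta'([t,\infty))+2\pi\Z$ is the increasing union of the Jordan domains $\inte K_{t_w}$ with $t_w<t$. It is therefore simply connected, and it is strictly increasing in $t$.

Let $v,w\in Q'$ with $t_v<t_w$ close to each other, and put $E=\eta'([t_v,t_w])$. This is a connected subset of $K_{t_w}$ of small diameter which contains $w$. By the Beurling estimate, $\wh g_{u_w}(-E)$ also has small diameter, uniformly on compact time intervals. As the times $t_w$ are dense, the chain has the local growth property. It therefore has a continuous driving function (see \cite{Pom} and \cite[Theorem~2.6]{LSW}), and $\wh W_{u_w}=\wh g_{u_w}(-w)$.

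Define $\wh O_{u_w}$ by \eqref{eqn::hat_pair}. By (S2), either $o_v=o_w$, or both points lie in $E$, or both lie in $E-2\pi$. Also, $\wh g_{u_v}$ and $\wh g_{u_w}$ are uniformly close on the closure of $\wh D_{u_v}$. In all three cases, $\wh O_{u_v}$ is close to $\wh O_{u_w}$. So $\wh O$ is locally uniformly continuous on a dense set of times, and it extends continuously.
\end{proof}

\subsection{Proof of Theorem~\ref{thm::reversal}}\label{subsec::identify}

From now on all objects refer to the reversed curve, and we drop the hats. In particular $\rho<-2$. Fix $u_0<u_1$, and choose the lift of the curve, with the corresponding representative of the field, so that $W_{u_0}\in[0,2\pi)$. Let $(\CG_u)_{u\ge u_0}$ be the right-continuous filtration generated by $(W,O)$, and put $\Fh_u=\Fh^{\rho,\mu}[D_u,W_u,O_u]$.

The times $u_w$ are stopping times. By Proposition~\ref{prop::below}, given $\CG_{u_w}$ the field in $D_{u_w}$ is a zero-boundary GFF plus $\Fh_{u_w}$. Any fixed time $u$ is a decreasing limit of stopping times which take values among the $u_w$. By continuity and backward martingale convergence, the same conditional law holds at time $u$.

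Let $G_u$ be the Green's function of $D_u$ on the cylinder, and let $x,x'$ be distinct points with large imaginary parts. Taking conditional means and covariances, we see that $\Fh_u(x)$ and $\Fh_u(x)\Fh_u(x')+G_u(x,x')$ are continuous local martingales on $[u_0,u_1]$. By the Loewner equation,
\begin{equation}\label{eqn::covariation}
d\langle\Fh(x),\Fh(x')\rangle_u=-dG_u(x,x')=\im p_u(x)\,\im p_u(x')\,du,\qquad p_u=\cot\frac{g_u-W_u}{2}.
\end{equation}

We now expand at $i\infty$. We have
\begin{gather*}
g_u(x)=x-iu+a_ue^{ix}+\cdots,\qquad p_u(x)=-i-2ie^ue^{-iW_u}e^{ix}+\cdots,\\
\partial_ua_u=-2ie^ue^{-iW_u}.
\end{gather*}
By \eqref{eqn::mean}, up to a deterministic affine function of $x$,
\[ \Fh_u(x)=B_u+\im\big(c_ue^{ix}+\cdots\big), \]
where
\begin{gather*}
B_u=\frac1k\Big(W_u+\frac\rho2O_u\Big)-k\mu u,\qquad Y_u=2e^{-iW_u}+\rho e^{-iO_u},\\
c_u=-\frac{e^u}{k}Y_u+\Big(k\mu-i\chi-\frac{i(\rho+2)}{2k}\Big)a_u.
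\end{gather*}
The processes $B$ and $c$ are Fourier coefficients of $\Fh_u$ on a horizontal line, so they are local martingales. By \eqref{eqn::covariation}, $d\langle B\rangle_u=du$ and $d\langle\Fh(x),B\rangle_u=-\im p_u(x)\,du$. Thus $B$ is a Brownian motion, which gives \eqref{eqn::pair} with $\theta=W-O$.

Moreover, $\Fh(x)+\int\im p(x)\,dB$ has zero quadratic variation and is therefore constant. This gives $dc_u=2ie^ue^{-iW_u}dB_u$. Solving for $Y$ and using $2k\chi=k^2-4$, we find that
\[ dY_u=-2ike^{-iW_u}dB_u-\big((k^2+\rho+2ik^2\mu)e^{-iW_u}+\rho e^{-iO_u}\big)du. \]
This equation holds at all times, including those at which $\theta_u\in\{0,2\pi\}$. By It\^o's formula,
\[ d|Y_u|^2=-4k\rho\sin\theta_u\,dB_u-2\rho\big((\rho+2)(1+\cos\theta_u)+k^2\cos\theta_u+2k^2\mu\sin\theta_u\big)du. \]
Since $|Y_u|^2=4+\rho^2+4\rho\cos\theta_u$ and $\rho\ne0$, this is \eqref{eqn::cos}.

Finally, the law of the original curve is invariant under scalings and rotations. Hence $\theta$ is stationary, and $W_0$ is independent of $\theta$ and uniform modulo $2\pi$. So $(W,O)$ is the driving pair of a whole-plane $\SLE_{\kappa'}^{\wh\mu}(\wh\rho)$. \qed

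\section{Whole-plane time-reversal symmetries}

In this section we prove Theorem~\ref{thm::classification}. Section~\ref{subsec::zero} treats $\rho=0$. In Section~\ref{subsec::at_most_one} we show that at most one boundary-filling weight gives a reversible curve. That argument applies to all $\kappa'>4$ and does not use Sections~\ref{sec::loops} and~\ref{sec::reversal}.

\subsection{The weight $-4$}\label{subsec::zero}

The following identity is reminiscent of Pitman's theorem \cite{Pit}. Its proof is the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem::minus_four}
For $\kappa'>4$ and $\mu\in\R$, the driving functions of whole-plane $\SLE_{\kappa'}^{-\mu}(-4)$ and whole-plane $\SLE_{\kappa'}^{\mu}(0)$ have the same law.
\end{lemma}

\begin{proof}
Let $\theta,B,W$ be associated with the first process. By \eqref{eqn::pair},
\[ W_t-W_s=2(\theta_t-\theta_s)-k(B_t-B_s)+k^2\mu(t-s). \]
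Let $\mathcal L$ be the generator of $\theta$. Choose $\psi_n\in C^2([0,2\pi])$ such that $\psi_n'$ vanishes near the endpoints and converges boundedly to $1$ on $(0,2\pi)$. The diffusion spends zero time at the endpoints, so It\^o's formula gives
\[ \theta_t-\theta_s-k(B_t-B_s)=\lim_{n\to\infty}\int_s^t\mathcal L\psi_n(\theta_r)\,dr\quad\text{in probability.} \]
A stationary diffusion on an interval is reversible. So $t\mapsto\theta_{-t}$ is a copy of $\theta$, driven by some Brownian motion $B^*$. The right side above is unchanged by time-reversal, and therefore
\[ \theta_t-\theta_s-k(B_t-B_s)=\theta_s-\theta_t-k(B^*_{-s}-B^*_{-t}). \]
It follows that $W_t-W_s=k(B^*_{-t}-B^*_{-s})+k^2\mu(t-s)$. These are the increments of the driving function of whole-plane $\SLE_{\kappa'}^\mu(0)$.
\end{proof}

\subsection{At most one boundary-filling weight is reversible}\label{subsec::at_most_one}

\begin{proposition}\label{prop::at_most_one}
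Fix $\kappa'>4$, $\rho_1,\rho_2\in(-2,\rho_c]$ and $\mu_1,\mu_2\in\R$. If whole-plane $\SLE_{\kappa'}^{\mu_i}(\rho_i)$ is reversible for $i=1,2$, then $\rho_1=\rho_2$.
\end{proposition}

The idea is that the curve creates its boundary in a way which does not depend on $\rho$, but fills it in a way which does. Time-reversal exchanges these two operations.

\begin{proof}
{\bf Step 1.} \emph{A piece of the curve whose boundary is later filled.} Consider either of the two processes. Fix a small $\delta>0$, and let
\[ A=\{\theta_0<\delta,\ \theta_1>2\pi-\delta,\ \theta_t\in(0,2\pi)\text{ for all }t\in[0,1]\}. \]
On $A$, let $\gamma=g_0(\eta'|_{[0,1]})-W_0$. By the Girsanov theorem, the laws of $(\theta_0,\gamma)$ restricted to $A$ are equivalent for the two processes. They are also absolutely continuous with respect to the law in which $\gamma$ is an ordinary radial $\SLE_{\kappa'}$.

Let $C$ be the hull of the single lift $\eta'([0,1])$ in $D_0$. On $A$, it is disjoint from its translates. The map $g_1$ takes its left boundary to an interval $(b,W_1)$. We have $O_1<b<O_1+\delta$, since the Loewner flow contracts the part of the old boundary which lies between the force point and $C$. By (S2) we can choose, as a function of $(\theta_0,\gamma)$, an open arc
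\[ J\subseteq f_1((b,O_1+2\delta))\cap D_0 \]
which locally has $\inte C$ on one side and $D_1$ on the other.

Let $E$ be the event that $\eta'$ visits $f_1(O_1+2\pi+3\delta)$ during the step from time $1$. For small $\delta$, (S1) and scaling show that $E$ has positive conditional probability given $\eta'|_{(-\infty,1]}$ on $A$.

On $A\cap E$, during this step the translate $\eta'-2\pi$ visits every point of $J$, while $\eta'$ does not meet $J$. By (S2), a dense subset of $J$ lies in the interior of the hull by the end of the step. Hence
\begin{equation}\label{eqn::J}
J\subseteq\eta'([1,\infty))-2\pi,\qquad\text{and}\qquad J\setminus\eta'([1,\infty))\text{ is dense in }J.
\end{equation}

{\bf Step 2.} \emph{The reversed curve meets $J$ at its force point.} By hypothesis, the time-reversal is a whole-plane $\SLE_{\kappa'}^{\mu_i}(\rho_i)$. Let $(\wh W,\wh O)$ be its driving pair and $\wh Z$ the set from (S3). We index these by the forward time $t$, and we do not rotate the picture. The domain of the reversed chain at time $t$ is the bottom component $\Omega_t$ of the complement of $\eta'([t,\infty))+2\pi\Z$. Note that $\eta'((-\infty,t])\subseteq\ol\Omega_t$.

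For $q\in J$, let $t_q$ be the last time in $[0,1]$ at which $\eta'$ visits $q$. We claim that $t_q\in\wh Z$ on $A\cap E$.

Fix $t\in(t_q,1]$. A small one-sided neighborhood $N\subseteq\inte C$ of $q$ is disjoint from $\eta'([t,\infty))+2\pi\Z$. The curve visits $N$ at times arbitrarily close to $t_q$, because it cannot stay in the simple arc $J$ for an interval of time. Hence $N\subseteq\Omega_t$.

By \eqref{eqn::J}, a subarc of $J$ around $q$ is therefore a boundary interval of $\Omega_t$, and a dense set of its points does not lie on $\eta'([t,\infty))$. Applying (S2) to the reversed curve, we see that the image of this interval is disjoint from $(\wh O_t,\wh O_t+2\pi)$.

On the other hand, $q$ is a limit of points of $N$ which are visited at times close to $t_q$. By local growth, the distance from the image of $q$ to $\wh W_t$ tends to $0$ as $t\downarrow t_q$. So $\wh W_{t_q}\in\{\wh O_{t_q},\wh O_{t_q}+2\pi\}$, as claimed.

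{\bf Step 3.} \emph{Comparison of the two curves.} By Step~1, we can couple the two processes so that, with positive probability, $A\cap E$ occurs for both and they have the same $(\theta_0,\gamma)$. We work on this event and identify the two copies of $C$ by the conformal maps $g_0-W_0$. The set $T=\{t_q:q\in J\}$ is the same for both curves, and it is uncountable. So we can fix $q\in J$ such that $s=t_q$ is a limit from below of points of $T$.

We claim that the two reversed chains coincide near their tips at time $s$. Let $U$ be a small neighborhood of $q$ which $J$ divides into two sides. For either chain, the image of a small half-disk around $\wh W_s$ is a connected subset of $U\setminus J$. It contains every point $\eta'(t)\in\Omega_s$ with $t<s$ close to $s$. These are exactly the nearby points $\eta'(t)$ outside of $J\cup\eta'([s,1])$, and they lie in $\inte C$. Both images therefore lie in the same component of $(U\cap\inte C)\setminus\eta'([s,1])$. This set is also a component of $\Omega_s\cap U$ for both chains, which proves the claim.

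By Schwarz reflection, the two chains are related for a short time by a conformal map defined near the tip. Their capacity parameterizations then differ by a $C^1$ time change with positive derivative \cite[Section~4.6]{Law}. The times at which the tip is the leftmost (resp.\ rightmost) point of the newly grown hull are the same for both chains.

Since $s\in\wh Z$ for both chains, (S3) shows that just after $s$ in reversed time, each set $\wh Z$ is one of these two sets of times. The two sets are disjoint apart from $s$. Both sets $\wh Z$ contain $T$, which accumulates at $s$. So the sets $\wh Z$ agree, and are non-empty, on a short open interval of time. Comparing their Hausdorff dimensions by (S3), we get
\[ \frac12-\frac{\rho_1+2}{\kappa'}=\frac12-\frac{\rho_2+2}{\kappa'}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm::classification}}

Suppose first that $\kappa'\in(4,8]$. The process is reversible for $\rho\ge\rho_c$ and every $\mu$, by \cite[Theorem~1.20 and Remark~5.10]{IG4}. (When $\mu\ne0$ the inversion must be the conformal map $z\mapsto1/z$, as in the proof given there. The map $z\mapsto1/\ol z$ changes the sign of $\mu$.) Proposition~\ref{prop::at_most_one} with $\rho_1=\rho_c$ then excludes every $\rho<\rho_c$.

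Now suppose that $\kappa'>8$, so that $0\in(-2,\rho_c)$. By Theorem~\ref{thm::reversal} and Lemma~\ref{lem::minus_four}, the process is reversible for $\rho=0$ and every $\mu$. Proposition~\ref{prop::at_most_one} with $\rho_1=0$ excludes every other $\rho\le\rho_c$.

The remaining case $\rho>\rho_c$ is covered by the argument of \cite[Remark~1.21]{IG4}, which applies for every $\mu$. Given its left and right boundaries, the curve is a chordal $\SLE_{\kappa'}(\rho_c;\rho_c)$ in each component between them \cite[Theorem~1.15]{IG4}. Its time-reversal in such a component is an ordinary chordal $\SLE_{\kappa'}$ \cite[Theorem~1.19]{IG4}. These two laws differ because $\rho_c\ne0$. \qed

\end{document}
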